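# The nilpotent variety of a restricted Lie algebra is irreducible

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Premet's 1989 conjecture that the nilpotent elements of a finite-dimensional restricted Lie algebra over an algebraically closed field form an irreducible variety. The proof works in every characteristic $p>0$ and does not use the classification of simple Lie algebras. In the classical proof one conjugates by an algebraic group. Here that role is played by families of toral elements.

## 1. Introduction

Let $\mathfrak g$ be a finite-dimensional restricted Lie algebra over an algebraically closed field $k$ of characteristic $p>0$. Its *nilpotent variety* is
$$\mathcal N(\mathfrak g)=\{x\in\mathfrak g : x^{[p]^j}=0\text{ for some }j\}.$$
Premet conjectured that $\mathcal N(\mathfrak g)$ is always irreducible [P1, Conjecture 1].

### Previous results

Let $MT(\mathfrak g)$ be the largest dimension of a torus in $\mathfrak g$. Premet proved that every irreducible component of $\mathcal N(\mathfrak g)$ has dimension $\dim\mathfrak g-MT(\mathfrak g)$; see [P1] and [P3, Theorem 4.2]. Irreducibility was known in the following cases, some with restrictions on $p$:

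- Lie algebras of connected algebraic groups, by conjugacy of Borel subgroups;
- the Jacobson–Witt algebras $W(m;\underline 1)$, by Premet [P2];
- the Poisson algebras, by Skryabin [Sk];
- the restricted special algebras, by Wei, Chang and Lu [WCL];
- the restricted Hamiltonian algebras, by Wei [We];
- the minimal $p$-envelopes of the Zassenhaus algebras $W(1;m)$ for $p>3$, by Chen [C1].

Chen [C2] also reduced the conjecture to semisimple algebras, and proved it for certain semisimple algebras with socle $S\otimes\mathcal O(m;\underline 1)$. The proofs for the Cartan type families use explicit normal forms or invariants. The $p$-envelopes of the other non-restricted Witt algebras are left open in [C1], and I know of no earlier proof for the contact or Melikian algebras.

### New results

**Theorem A.** *For every prime $p$ and every finite-dimensional restricted Lie algebra $\mathfrak g$ over an algebraically closed field of characteristic $p$, the variety $\mathcal N(\mathfrak g)$ is irreducible.*

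For example, in positive characteristic the nilpotent derivations of any finite-dimensional $k$-algebra form an irreducible variety.

An element $h$ is *toral* if $h^{[p]}=h$. Let $\mathcal T$ be the variety of toral elements, and let $\mathfrak g^h$ be the centralizer of $h$. We prove Theorem A together with the following statement.

**Theorem B.** *For every connected component $X$ of $\mathcal T$, the set*
$$F_X=\{h+y : h\in X,\ y\in\mathcal N(\mathfrak g^h)\}$$
*is closed and irreducible, and its asymptotic cone is $\mathcal N(\mathfrak g)$.*

**Corollary C.** *For $r\ge1$, the elements $h\in X$ with $MT(\mathfrak g^h)\le MT(\mathfrak g)-r$ form a closed subset of $X$ that is empty or has codimension at least $r+1$.*

### Method

One of our constructions resembles the *grading switching* used by Avitabile and Mattarei [AM] to construct thin Lie algebras. They move a cyclic grading along a homogeneous derivation by an operator that need not be an automorphism. This extends the toral switching of Winter, Block–Wilson and Premet; see [PS, §2.1].

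A general restricted Lie algebra has too few automorphisms for the classical proof of Theorem A, but its gradings can still be switched. Our gradings come from toral elements, so we follow the toral element and do not need the explicit Laguerre operators of [AM]. We do need to switch along non-homogeneous elements and in algebraic families. This is set up in Section 3.

The proof then has two steps.

1. We compute the multiplicity of the $p$-map along a component of $F_X$ in two ways, once from degrees and once by switching into a centralizer. By induction on $\dim\mathfrak g$, this gives Theorem B for $X\ne\{0\}$. The degree computation is familiar from the study of totally invariant subvarieties in projective dynamics.
2. By Engel's theorem, a proper maximal nil subalgebra is normalized by a nonzero toral element. Switching these toral elements along a well-chosen family of nil subalgebras sweeps out a whole $F_X$. Passing to the asymptotic cone gives Theorem A.

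## 2. Conventions

Put $n=\dim\mathfrak g$, $\mathcal N=\mathcal N(\mathfrak g)$, $d=\dim\mathcal N$ and $P(x)=x^{[p]}$. We use the following standard facts [SF, Chapter 2].

- The map $P$ is given by homogeneous polynomials of degree $p$. The same polynomials give the $p$-map of $\mathfrak g\otimes R$ for any commutative $k$-algebra $R$.
- If $[x,y]=0$, then $P(x+y)=P(x)+P(y)$.
- The differential of $P$ at $x$ is $(\operatorname{ad}x)^{p-1}$.
- If $x\notin\mathcal N$, the abelian restricted subalgebra $\sum_i kP^i(x)$ contains a nonzero toral element.

The nonzero iterates $P^i(x)$ of a nilpotent element are linearly independent. Hence
$$\mathcal N=(P^n)^{-1}(0),\qquad P^{-1}(\mathcal N)=\mathcal N. \tag{1}$$

Closed subsets carry their reduced scheme structure. A *cone* is a closed subset of an affine space defined by homogeneous polynomials.

**Lemma 2.1.** *Let $f:V\to V$ be a polynomial map of an affine space over $k$, and let $C\subseteq V$ be closed and irreducible. Every irreducible component of $f^{-1}(C)$ has dimension at least $\dim C$.*

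*Proof.* The set $f^{-1}(C)$ is isomorphic to the subset of $V\times C$ cut out by the $\dim V$ equations $y=f(x)$. ∎

For a nonempty closed subset $C\subseteq V$, let $\widehat C\subseteq V\times\mathbb A^1$ be the closure of $\{(\lambda x,\lambda):x\in C,\ \lambda\in k^*\}$. The *asymptotic cone* of $C$ is
$$C_\infty=\{x:(x,0)\in\widehat C\}.$$
It contains $0$ and lies in every cone containing $C$. If $C$ is irreducible, then $\widehat C$ is irreducible of dimension $\dim C+1$, and $\dim C_\infty=\dim C$ by the principal ideal theorem.

## 3. Switching gradings

A toral element $h$ defines a grading $\mathfrak g=\bigoplus_{i\in\mathbb F_p}\mathfrak g_i(h)$ by the eigenspaces of $\operatorname{ad}h$. Here $\mathfrak g_0(h)=\mathfrak g^h$ and $\bigoplus_{i\ne0}\mathfrak g_i(h)=[h,\mathfrak g]$.

If $x\in\mathfrak g_i(h)$ is nilpotent and $i\ne0$, Jacobson's formula gives
$$P^n(h+x)=h+x+x^{[p]}+x^{[p]^2}+\cdots.$$
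Up to the normalization of $x$, the right side is the toral element produced by classical switching. The left side makes sense without any homogeneity assumption, which suggests the following definition. Put
$$F=\{x\in\mathfrak g:P(x)-x\in\mathcal N\}=\{x:P^{n+1}(x)=P^n(x)\},$$
and define the *switching map*
$$\pi:F\to\mathcal T,\qquad \pi(x)=P^n(x).$$

For $x\in F$, the toral element $\pi(x)$ commutes with $x$, and $P^n(x-\pi(x))=0$. Conversely, if $h$ is toral and $y\in\mathcal N(\mathfrak g^h)$, then $P^n(h+y)=h$. Therefore
$$\pi^{-1}(h)=h+\mathcal N(\mathfrak g^h). \tag{2}$$
This also holds over every algebraically closed extension of $k$. In particular, $F_X=\pi^{-1}(X)$ is closed. From (1) and the definitions,
$$P^{-1}(F)=F,\qquad \pi\circ P=\pi\ \text{ on }F. \tag{3}$$

**Lemma 3.1.** *Every irreducible component of $\mathcal N$ or of $F$ has dimension $d$, and $F_\infty\subseteq\mathcal N$.*

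*Proof.* Let $Z$ be a component of $\mathcal N$ of dimension $d$. It is a cone, so $0\in Z$, and (1) gives $(P^n)^{-1}(Z)=\mathcal N$. By Lemma 2.1, every component of $\mathcal N$ has dimension $d$.

The set $F$ is the preimage of $\mathcal N$ under $x\mapsto P(x)-x$. So its components have dimension at least $d$, again by Lemma 2.1.

The equation $P^n(P(x)-\lambda^{p-1}x)=0$ holds on $\widehat F$. Setting $\lambda=0$ gives $F_\infty\subseteq\mathcal N$. Hence the components of $F$ have dimension at most $d$. ∎

The next lemma is switching in families. Suppose $x$ has degree zero and acts invertibly on the components of nonzero degree. When $x$ moves, the grading can be moved with it, uniquely in the étale topology, so that $x$ keeps degree zero. The smoothness assertion is a version of the smoothness of schemes of tori proved by Farnsteiner and Voigt [FV].

Put
$$E=\{(h,x)\in\mathcal T\times\mathfrak g:[h,x]=0\}.$$
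Let $E^\circ\subseteq E$ be the open subset on which $\operatorname{ad}x$ is invertible on $[h,\mathfrak g]$.

**Lemma 3.2.** *The variety $\mathcal T$ is smooth, with tangent space $[h,\mathfrak g]$ at $h$. The variety $E$ is a vector bundle over $\mathcal T$ and has pure dimension $n$. The map*
$$\varepsilon:E^\circ\to\mathfrak g,\qquad (h,x)\mapsto x,$$
*is étale.*

*Proof.* We apply the infinitesimal lifting criterion to the scheme defined by $P(h)=h$. Let $J$ be an ideal with $J^2=0$ in a commutative $k$-algebra $R$. Suppose $h\in\mathfrak g\otimes R$ and $u=P(h)-h\in\mathfrak g\otimes J$. Then $[h,u]=0$ and $P(u)=0$, so
$$P(h+u)=P(h)=h+u.$$
Thus toral elements lift, and the scheme is smooth. Its tangent space at $h$ is $\{y:(\operatorname{ad}h)^{p-1}y=y\}=[h,\mathfrak g]$.

The operator $(\operatorname{ad}h)^{p-1}$ is an idempotent endomorphism of the trivial bundle $\mathcal T\times\mathfrak g$, and its kernel is $E$. So $E$ is a vector bundle. Its dimension at $(h,x)$ is $\dim[h,\mathfrak g]+\dim\mathfrak g^h=n$.

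A tangent vector $(y,z)$ to $E$ at $(h,x)$ satisfies $y\in[h,\mathfrak g]$ and $[y,x]+[h,z]=0$. At a point of $E^\circ$, the condition $z=0$ forces $y=0$. So the differential of $\varepsilon$ is injective, hence bijective. ∎

In particular, $0$ is an isolated point of $\mathcal T$. Since $\pi^{-1}(0)=\mathcal N$, the set
$$F^\times=F\setminus\mathcal N=\bigsqcup_{X\ne\{0\}}F_X$$
is closed, and all its components have dimension $d$.

## 4. Totally invariant subvarieties

In this section and the next, points may be non-closed points of schemes.

Let $M$ be a smooth scheme of finite type over a field, and let $f:M\to M$ be a morphism over that field. An irreducible closed subset $C$ is *totally invariant* if $f^{-1}(C)=C$ as sets. If $\eta$ is the generic point of such a $C$, define
$$\mu(f,C)=\sum_i(-1)^i\operatorname{length}_{\mathcal O_{M,\eta}}\operatorname{Tor}_i^{\mathcal O_{M,f(\eta)}}\big(\mathcal O_{C,f(\eta)},\mathcal O_{M,\eta}\big).$$
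This is Serre's formula for the coefficient of $[C]$ in $f^*[C]$. Equivalently, it is the alternating length of the derived pullback $Lf^*\mathcal O_C$ at $\eta$. The lengths are finite because $f^{-1}(C)=C$, and the sum is finite because $M$ is regular. We do not assume that $f$ is finite, flat or dominant.

**Lemma 4.1.** *Let $C\subseteq M$ be totally invariant for $f$.*

*(a) Let $\varepsilon:M'\to M$ be smooth, and let $f':M'\to M'$ satisfy $\varepsilon f'=f\varepsilon$. If $C'\subseteq M'$ is totally invariant for $f'$ and is an open subset of $\varepsilon^{-1}(C)$, then $\mu(f',C')=\mu(f,C)$.*

*(b) Let $q:M\to S$ be a smooth morphism with $qf=q$, and put $\xi=q(\eta)$. Then $\mu(f,C)=\mu(f_\xi,C_\xi)$, where the right side is computed in the fibre $M_\xi$ over the residue field $\kappa(\xi)$.*

*Proof.* (a) The scheme $\varepsilon^{-1}(C)$ is smooth over $C$, hence reduced, and $C'$ is open and closed in it. So $\varepsilon^*\mathcal O_C$ agrees with $\mathcal O_{C'}$ near $C'$. Since $f'(C')\subseteq C'$ and $\varepsilon$ is flat, near $C'$ we have
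$$Lf'^*\mathcal O_{C'}\cong Lf'^*\varepsilon^*\mathcal O_C\cong\varepsilon^*Lf^*\mathcal O_C.$$
The generic point $\eta'$ of $C'$ maps to $\eta$. The map $\mathcal O_{M,\eta}\to\mathcal O_{M',\eta'}$ is flat, and the first maximal ideal generates the second. So this base change preserves lengths.

(b) Put $R=\mathcal O_{S,\xi}$, with maximal ideal $\mathfrak m$. Put $A=\mathcal O_{M,f(\eta)}$, $A'=\mathcal O_{M,\eta}$ and $L=\mathcal O_{C,f(\eta)}$. Both $A$ and $A'$ are flat over $R$, so
$$(A/\mathfrak mA)\otimes_A^{\mathbf L}A'\cong(R/\mathfrak m)\otimes_R^{\mathbf L}A'\cong A'/\mathfrak mA'.$$
Since $C$ is reduced and maps into the closure of $\xi$, we have $\mathfrak mL=0$. Thus $L$ is also the local ring at $f(\eta)$ of the integral scheme $C_\xi$, and
$$L\otimes_A^{\mathbf L}A'\cong L\otimes_{A/\mathfrak mA}^{\mathbf L}(A'/\mathfrak mA').$$
The two sides compute the two multiplicities. ∎

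**Lemma 4.2.** *Let $V=\mathbb A^r$ over a field $\kappa$, and let $f:V\to V$ be given by homogeneous polynomials of degree $p$. Let $C$ be totally invariant, of codimension $c$.*

*(a) If $C$ is a cone, then $\mu(f,C)=p^c$.*

*(b) If $\kappa=k$ and $\dim f^{-1}(C_\infty)\le\dim C$, then $f^{-1}(C_\infty)=C_\infty$ and $\mu(f,C)=p^c$.*

*Proof.* (a) Take a finite graded free resolution of $\kappa[C]$ over $\kappa[V]$. It expresses the Hilbert series of $\kappa[C]$ as $K(t)/(1-t)^r$, where
$$K(t)=(1-t)^cK_0(t),\qquad K_0(1)=\deg C>0.$$

Pull the resolution back by $f$. The result is a complex of graded free modules in which every degree shift has been multiplied by $p$. Its homology modules $H_i$ are supported on $C$, and their Hilbert series satisfy
$$\sum_i(-1)^i\operatorname{Hilb}(H_i,t)=\frac{K(t^p)}{(1-t)^r}.$$

Multiply by $(1-t)^{r-c}$ and set $t=1$. The term of $H_i$ becomes $\deg C$ times the length of $H_i$ at the generic point of $C$. Hence $\mu(f,C)\deg C=p^c\deg C$.

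(b) Let $\Phi(x,\lambda)=(f(x),\lambda^p)$. Where $\lambda\ne0$, the sets $\Phi^{-1}(\widehat C)$ and $\widehat C$ agree, because $f^{-1}(C)=C$. So $\Phi^{-1}(\widehat C)$ contains $\widehat C$, and any other component of it lies in $f^{-1}(C_\infty)\times\{0\}$.

Such a component would have dimension at most $\dim C<\dim\widehat C$, contrary to Lemma 2.1. Hence $\Phi^{-1}(\widehat C)=\widehat C$. Setting $\lambda=0$ gives $f^{-1}(C_\infty)=C_\infty$.

The cone $\widehat C$ has codimension $c$, so $\mu(\Phi,\widehat C)=p^c$ by (a). Apply Lemma 4.1(a) to the inclusion $V\times\mathbb G_m\to V\times\mathbb A^1$ and to the smooth map $V\times\mathbb G_m\to V$ given by $(x,\lambda)\mapsto x/\lambda$. This gives $\mu(f,C)=\mu(\Phi,\widehat C)$. ∎

## 5. The varieties $F_X$

**Proposition 5.1.** *Assume Theorem A in dimensions less than $n$, over all algebraically closed fields of characteristic $p$. Let $X\ne\{0\}$ be a connected component of $\mathcal T$. Then $F_X$ is irreducible and $(F_X)_\infty=\mathcal N$.*

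*Proof.* The variety $X$ is smooth and connected, hence irreducible.

**Step 1: every fibre of $\pi:F_X\to X$ is irreducible.**

Let $\xi\in X$, and let $K$ be an algebraic closure of $\kappa(\xi)$. The point $\xi$ gives a nonzero toral element $h\in\mathfrak g\otimes K$. Let $\mathfrak c$ be its centralizer. By (2), the geometric fibre over $\xi$ is $h+\mathcal N(\mathfrak c)$.

The line $Kh$ is a central restricted ideal of $\mathfrak c$. Consider the projection
$$\mathcal N(\mathfrak c)\longrightarrow\mathcal N(\mathfrak c/Kh).$$
If $y\in\mathfrak c$ is nilpotent modulo $Kh$, then $P^n(y)=ah$ for some $a\in K$, and
$$P^n(y+bh)=(a+b^{p^n})h.$$
So exactly one element of $y+Kh$ is nilpotent, and the projection is bijective. It is also finite, being the linear projection of a cone along a line that meets the cone only in $0$. Hence it is a homeomorphism.

The target is irreducible by hypothesis. So the geometric fibre is irreducible, and therefore so is $\pi^{-1}(\xi)$.

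**Step 2: some component of $F_X$ is totally invariant.**

For an irreducible component $C$ of $F_X$, let $\xi_C$ be the image under $\pi$ of its generic point. Let $Y_C$ be the closure of $\xi_C$. By Step 1, the closure of $\pi^{-1}(\xi_C)$ is irreducible. It contains $C$, so
$$C=\overline{\pi^{-1}(\xi_C)}. \tag{4}$$
Thus $Y_C$ determines $C$. By (3), $P$ preserves the fibres of $\pi$, so (4) also gives $P(C)\subseteq C$.

Now fix a component $C$ with $\dim Y_C$ as small as possible. By (3), $P^{-1}(C)$ lies in $\pi^{-1}(Y_C)$. By Lemmas 2.1 and 3.1, each component of $P^{-1}(C)$ is therefore a component $C_1$ of $F_X$ with $Y_{C_1}\subseteq Y_C$. Minimality forces $Y_{C_1}=Y_C$, so $C_1=C$. Hence
$$P^{-1}(C)=C.$$

**Step 3: the multiplicity, computed from degrees.**

By Lemma 3.1 and (1), $P^{-1}(C_\infty)\subseteq\mathcal N$. Since $\dim\mathcal N=d=\dim C$, Lemma 4.2(b) applies. It gives
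$$\mu(P,C)=p^{\,n-d} \tag{5}$$
and $P^{-1}(C_\infty)=C_\infty$. As $0\in C_\infty$, it follows that $\mathcal N=(P^n)^{-1}(0)\subseteq C_\infty$. Therefore
$$C_\infty=\mathcal N. \tag{6}$$

**Step 4: the multiplicity, computed by switching.**

Define $\widetilde P:E\to E$ by $\widetilde P(h,x)=(h,P(x))$. It preserves $E^\circ$, and $\varepsilon\widetilde P=P\varepsilon$. Put
$$\widetilde C=\{(\pi(x),x):x\in C\}.$$
This is an irreducible closed subset of $E$, with the following properties.

- It lies in $E^\circ$, because $\operatorname{ad}x$ is the sum of $\operatorname{ad}\pi(x)$ and a commuting nilpotent operator.
- It is open in $\varepsilon^{-1}(C)$, because it is the image of a section of the étale map $\varepsilon^{-1}(C)\to C$.
- It is totally invariant for $\widetilde P$. Indeed, $(h,P(x))\in\widetilde C$ means that $P(x)\in C$ and $h=\pi(P(x))$. By Step 2 and (3), this is equivalent to $x\in C$ and $h=\pi(x)$.

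Applying Lemma 4.1(a) to $\varepsilon$ and to the inclusion $E^\circ\subseteq E$ gives $\mu(P,C)=\mu(\widetilde P,\widetilde C)$.

By Lemma 4.1(b), this number can be computed in the fibre of $E\to\mathcal T$ over $\xi=\xi_C$. Let $h\in\mathfrak g\otimes\kappa(\xi)$ be the corresponding toral element. The fibre $E_\xi$ is the centralizer of $h$, an affine space of dimension $n-\dim X$. By (2) and (4),
$$\widetilde C_\xi=h+\{y\in E_\xi:P^n(y)=0\},$$
and this set has dimension $d-\dim Y_C$.

On $E_\xi$ we have $P(h+y)=h+P(y)$. So translation by $-h$ commutes with $P$ and carries $\widetilde C_\xi$ to a totally invariant cone. Lemma 4.2(a) gives
$$\mu(P,C)=p^{\,(n-\dim X)-(d-\dim Y_C)}. \tag{7}$$

**Step 5: comparison.**

Equations (5) and (7) give $\dim Y_C=\dim X$. Since $\dim Y_C$ was minimal, every component $C_1$ of $F_X$ has $Y_{C_1}=X$. By (4), there is only one component. Thus $F_X=C$, and (6) completes the proof. ∎

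## 6. Proof of Theorems A and B

A *nil subalgebra* is a restricted subalgebra contained in $\mathcal N$.

**Lemma 6.1.** *Let $\mathfrak u\ne\mathfrak g$ be a maximal nil subalgebra. There is a nonzero toral element $h$ with $[h,\mathfrak u]\subseteq\mathfrak u$.*

*Proof.* The normalizer $\mathfrak q$ of $\mathfrak u$ is a restricted subalgebra, and $\mathfrak u$ is a restricted ideal of $\mathfrak q$. Engel's theorem, applied to the action of $\mathfrak u$ on $\mathfrak g/\mathfrak u$, gives an element $z\in\mathfrak q\setminus\mathfrak u$.

If $z$ were nilpotent, its image would generate a nonzero nil subalgebra of $\mathfrak q/\mathfrak u$. The preimage of that subalgebra would be a nil subalgebra larger than $\mathfrak u$. So $z\notin\mathcal N$, and $\sum_i kP^i(z)\subseteq\mathfrak q$ contains a nonzero toral element. ∎

**Proof of Theorem A.** We use induction on $n$, simultaneously over all algebraically closed fields of characteristic $p$. There is nothing to prove if $\mathcal N=\mathfrak g$, which includes the case $n=0$. So assume $\mathcal N\ne\mathfrak g$. By induction, Proposition 5.1 applies to $\mathfrak g$.

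*Choosing a component.* The nil subalgebras of dimension $j$ form a closed subset $\mathcal G_j$ of the Grassmannian $\operatorname{Gr}_j(\mathfrak g)$. Since $\mathcal G_j$ is projective, the union $\mathcal N_j$ of its members is closed in $\mathfrak g$. Every nilpotent element generates a nil subalgebra, so $\mathcal N=\bigcup_j\mathcal N_j$.

Let $m$ be the **largest** integer with $\dim\mathcal N_m=d$. Then
$$\mathcal N_{>m}=\bigcup_{j>m}\mathcal N_j$$
is closed, and is either empty or of dimension less than $d$.

Choose an irreducible component $\mathcal G$ of $\mathcal G_m$ whose members have a union $Z$ of dimension $d$. The set $Z$ is the image of the tautological vector bundle over the irreducible projective variety $\mathcal G$. So it is closed and irreducible. We shall prove that $Z=\mathcal N$.

*Enlarging the subalgebras.* Consider the projective variety
$$\mathcal B=\{(\mathfrak u,\mathfrak b)\in\mathcal G\times\operatorname{Gr}_{m+1}(\mathfrak g):\ \mathfrak u\subseteq\mathfrak b,\ [\mathfrak b,\mathfrak b]\subseteq\mathfrak u,\ P(\mathfrak b)\subseteq\mathfrak b\}.$$
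Let $B$ be the union of the subspaces $\mathfrak b$ that occur. It is a closed cone in $\mathfrak g$.

For $(\mathfrak u,\mathfrak b)\in\mathcal B$, the quotient $\mathfrak b/\mathfrak u$ is a one-dimensional restricted Lie algebra. There are two cases.

- If its $p$-map is zero, then $\mathfrak b$ is a nil subalgebra, so $\mathfrak b\subseteq\mathcal N_{>m}$.
- Otherwise it is spanned by a toral element $a+\mathfrak u$. Then $\mathfrak b\cap\mathcal N=\mathfrak u\subseteq Z$. Every $y\in a+\mathfrak u$ satisfies $P(y)-y\in\mathfrak u$, so $a+\mathfrak u\subseteq F^\times$. Moreover, $\mathfrak b\setminus\mathfrak u=k^*(a+\mathfrak u)$.

Consequently,
$$B\cap\mathcal N\subseteq Z\cup\mathcal N_{>m}, \tag{8}$$
$$B\setminus\mathcal N\subseteq k^*\cdot(B\cap F^\times). \tag{9}$$

*The cone $B$ contains some $F_X$.* Let $x\in Z\setminus\mathcal N_{>m}$, and choose $\mathfrak u\in\mathcal G$ containing $x$. This $\mathfrak u$ is a maximal nil subalgebra, since otherwise $x\in\mathcal N_{>m}$. It is proper because $\mathcal N\ne\mathfrak g$.

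Take $h$ as in Lemma 6.1. Then $(\mathfrak u,kh+\mathfrak u)\in\mathcal B$, and $x+\lambda h\in B\setminus\mathcal N$ for all $\lambda\ne0$. Hence $x$ lies in the closure of $B\setminus\mathcal N$. Such points $x$ are dense in $Z$, so
$$Z\subseteq\overline{B\setminus\mathcal N}.$$

No irreducible component of the right side is contained in $\mathcal N$. A component containing $Z$ therefore contains it properly, and has dimension at least $d+1$. By (9),
$$\dim(B\cap F^\times)\ge d.$$
All components of $F^\times$ have dimension $d$, so $B$ contains one of them. By Proposition 5.1, that component is $F_X$ for some $X\ne\{0\}$.

*Conclusion.* Since $B$ is a closed cone containing $F_X$, Proposition 5.1 gives
$$\mathcal N=(F_X)_\infty\subseteq B.$$
By (8), $\mathcal N=Z\cup\mathcal N_{>m}$. Every component of $\mathcal N$ has dimension $d$ by Lemma 3.1, so none lies in $\mathcal N_{>m}$. Hence $\mathcal N=Z$. ∎

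**Proof of Theorem B.** For $X=\{0\}$ we have $F_X=\mathcal N$, which is an irreducible cone by Theorem A. For $X\ne\{0\}$, apply Proposition 5.1, whose hypothesis has now been proved. ∎

**Proof of Corollary C.** We use Premet's formula $\dim\mathcal N(\mathfrak h)=\dim\mathfrak h-MT(\mathfrak h)$, valid for every finite-dimensional restricted Lie algebra $\mathfrak h$ over $k$ [P3, Theorem 4.2]. For $h\in X$ we have $\dim\mathfrak g^h=n-\dim X$. So (2) gives
$$\dim\pi^{-1}(h)=d-\dim X+\big(MT(\mathfrak g)-MT(\mathfrak g^h)\big).$$

Thus the set $X_r$ in the statement is the locus where the fibre dimension is at least $d-\dim X+r$. The fibres are irreducible and $\pi$ has the section $h\mapsto h$, so $X_r$ is closed by upper semicontinuity of fibre dimension.

Since $F_X$ is irreducible of dimension $d$, its general fibre has dimension $d-\dim X$. Hence $\pi^{-1}(X_r)$ is a proper closed subset of $F_X$. If $X_r$ is nonempty, then
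$$\dim X_r+(d-\dim X+r)\le d-1,$$
which is the required bound. ∎
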